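\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\troot}{\tau_{\mathrm{root}}}
\newcommand{\tfac}{\tau_{\mathrm{fac}}}
\newcommand{\dlim}{\operatorname{lim}}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{obs}[thm]{Observation}

\begin{document}

\title{Real polynomials and Smale's topological complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many branchings an algorithm needs in order to approximate all the roots of a real polynomial of degree $n$, or to split it approximately into real factors of degree at most two. For both problems and every $n\geq 2$ other than $3$, the answer is $m-D(m)$, where $m=\lfloor n/2\rfloor$ and $D(m)$ is the least digit sum of $m$ in a prime base.
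\end{abstract}

\maketitle

\section*{Introduction}

The topological complexity of a computational problem, introduced by Smale \cite{Sma87}, is the least number of branchings in an algorithm that solves it. Smale's example was the approximation of all roots of a complex polynomial of degree $m$. Let $D_p(m)$ be the sum of the digits of $m$ in base $p$, and let $D(m)$ be the minimum of $D_p(m)$ over all primes. Vassiliev \cite{Vas88,Vas94} proved that the complexity of Smale's problem lies between $m-D(m)$ and $m-1$. The lower bound comes from the Schwarz genus of the covering of the unordered configuration space of $m$ points in the plane by the ordered one. De Concini, Procesi and Salvetti \cite{DPS04} found that this genus is $5$ for $m=6$. Arone \cite{Aro06} showed that it is less than $m$ when $m$ is neither a prime power nor twice a prime power.

Here we are concerned with polynomials with \emph{real} coefficients. Their discriminant separates the space of inputs, and an algorithm must work across it, where two real roots turn into a conjugate pair. Vassiliev studied the search for a single real root in \cite{Vas11}, and in \cite{Vas15} he drew attention to the problem of computing the genus of maps that are not fibre bundles. For all the roots of a real polynomial of degree $n$, with $m=\lfloor n/2\rfloor$, his complex results give the bounds $m-D(m)$ and $n-1$. These differ by a factor of more than two, and we know of no better ones in the literature.

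Write $\troot(n)$ for the complexity of approximating all the roots of a real polynomial of degree $n$. Write $\tfac(n)$ for the complexity of approximating the polynomial by a product of real quadratic factors, with one linear factor if $n$ is odd. We compute both numbers in every degree.

\begin{thm*}
Let $n\geq 2$ and $m=\lfloor n/2\rfloor$. If $n\neq 3$, then
\[ \troot(n)=\tfac(n)=m-D(m). \]
In the remaining case, $\troot(3)=\tfac(3)=1$.
\end{thm*}

The complex problem of degree $m$ is contained in the real problem of degree $2m$. So the theorem also gives the exact answer to Smale's original question (Corollary \ref{complex}).

For fibrations, the translation of the genus into a question about fibrewise joins is due to Schwarz \cite{Sch66}, and the stable obstruction to a section is treated by Klein and Williams \cite{KW07}. The idea of killing an obstruction one prime at a time is familiar from \"Ozaydin's work on the topological Tverberg problem \cite{Oza87}. We make these tools work for a map that is not a fibration, and is not even open. The essential point is that, although the space of inputs has dimension $n$, all obstruction groups vanish from degree $m$ on.

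Section \ref{algorithms} relates algorithms to approximate sections, recalls the lower bound and treats the degrees up to four. In section \ref{join} we obtain approximate sections from points of a homotopy limit, and section \ref{duality} identifies homotopy limits over a sphere with shifted homotopy colimits. Section \ref{strata} proves the vanishing theorem by stratifying configurations of points in the closed upper half plane. The main theorem is proved in section \ref{degrees}. Degree five lies outside the stable range and is settled in the Appendix.

\subsection*{Notation and Conventions}
Throughout, $n\geq2$ and $m=\lfloor n/2\rfloor$. The space $P_n$ of monic real polynomials of degree $n$ is identified with $\R^n$ by means of the coefficients, and $P_0$ is a point. We put
\[ Y=(P_2)^m\times P_{n-2m}\cong\R^n \]
and let $\pi:Y\to P_n$ be multiplication. This map is proper and surjective, with finite fibres. A number $\lambda>0$ acts on $P_n$ and on $Y$ by multiplying all roots by $\lambda$. We call this action \emph{scaling}. It commutes with $\pi$, and every orbit in $P_n$ other than $\{x^n\}$ meets the unit sphere $S\subset P_n$ exactly once.

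For a nonempty finite set $A$, the $g$-fold join $J^gA$ consists of the ordered formal sums $t_1a_1+\dots+t_ga_g$, where $a_i\in A$, $t_i\geq0$ and $\sum t_i=1$. The label $a_i$ is forgotten when $t_i=0$. This space is $(g-2)$-connected, and it is contractible if $A$ is a point.

The sphere spectrum is denoted by $\Sph$, and $H^{BM}_*$ is integral Borel--Moore homology. We use the fact that a compact semialgebraic set has a triangulation compatible with any finite family of semialgebraic subsets \cite{BCR98}. For homotopy limits and colimits we refer to \cite{BK72}.

\section{Algorithms and approximate sections}\label{algorithms}

We first fix the model of computation, following \cite{Sma87}. An \emph{algorithm} is a finite rooted tree. A computation node performs an arithmetic operation on real numbers, which may be inputs, constants or earlier results. A branching node tests an inequality $h\geq0$ and has two successors. The output is read at the leaves. No admissible input may lead to a division by zero.

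\begin{defi}
Let $Q\subset P_n$ be the cube of polynomials whose coefficients lie in $[-1,1]$. Given $f\in Q$, the \emph{root problem} with precision $\varepsilon$ asks for $z\in\C^n$ such that $|z_i-\zeta_i|<\varepsilon$ for some numbering $\zeta_1,\dots,\zeta_n$ of the roots of $f$. The \emph{factorization problem} asks for $y\in Y$ with $|\pi(y)-f|<\varepsilon$. For each problem, take the least number of branching nodes in an algorithm that solves it on $Q$. The suprema of these numbers over $\varepsilon>0$ are $\troot(n)$ and $\tfac(n)$.
\end{defi}

\begin{defi}
Let $X$ be a compact metric space and let $\varphi:X\to P_n$ be continuous. An \emph{$\varepsilon$-lift} of $\varphi$ on $A\subset X$ is a continuous map $s:A\to Y$ with $|\pi s-\varphi|<\varepsilon$. If $\varphi$ is an inclusion we speak of an \emph{$\varepsilon$-section}. Let $g(n)$ be the least $g$ such that, for every $\varepsilon>0$, every compact subset of $P_n$ is covered by $g$ relatively open sets admitting $\varepsilon$-sections.
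\end{defi}

Small jumps in a lift can be smoothed out.

\begin{lem}\label{smooth}
Given $\varphi:X\to P_n$ and $\varepsilon>0$, there is $\delta>0$ with the following property. Let $A\subset X$, and let $z:A\to Y$ be any function with $|\pi z-\varphi|<\delta$. Suppose that each $a\in A$ has a neighbourhood in $A$ on which $|z-z(a)|<\delta$. Then $\varphi$ has an $\varepsilon$-lift on an open set containing $A$.
\end{lem}

\begin{proof}
For $a\in A$ choose $r_a>0$ such that $|z-z(a)|<\delta$ on $A\cap B(a,2r_a)$ and $|\varphi-\varphi(a)|<\delta$ on $B(a,r_a)$. Take a partition of unity $(\rho_a)$ subordinate to the balls $B(a,r_a)$, and put $s=\sum\rho_az(a)$ on their union.

Given a point $b$ of the union, choose $a_0$ with the largest radius among the finitely many $a$ with $\rho_a(b)>0$. All of these lie in $B(a_0,2r_{a_0})$, so $|s(b)-z(a_0)|<\delta$. Also $|\pi z(a_0)-\varphi(b)|<2\delta$. For $\delta\leq1$, properness of $\pi$ confines the values of $z$ and $s$ to a fixed bounded set, on which $\pi$ is uniformly continuous. Hence $s$ is an $\varepsilon$-lift when $\delta$ is small.
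\end{proof}

\begin{obs}\label{sphere}
By the lemma, the sets in the definition of $g(n)$ need not be open. Moreover, it is enough to cover the sphere $S$. Indeed, an approximate section on $A\subset S$ extends by scaling to the cone on $A$, continuously at the vertex $x^n$. On a compact part of the cone the error grows by a bounded factor.
\end{obs}

The next lemma is the usual product inequality for the category of a space, in the form we need.

\begin{lem}\label{product}
Let $m=q_1+\dots+q_k$ with $q_i\geq1$, and let
\begin{equation}\label{mu}
\mu:P_{2q_1}\times\dots\times P_{2q_k}\times P_{n-2m}\longrightarrow P_n
\end{equation}
be multiplication. For every $\varepsilon>0$, each compact subset of the source is covered by $1+\sum_i(g(2q_i)-1)$ open sets on which $\mu$ has $\varepsilon$-lifts.
\end{lem}

\begin{proof}
We may assume that the compact set is a product. Cover its $i$th factor by $g(2q_i)$ open sets with sufficiently accurate sections, and choose a subordinate partition of unity. At a point of the product, let $I_i$ be the set of indices at which the $i$th partition attains its maximum. On the locus where $I_1,\dots,I_k$ are prescribed, choosing one index from each $I_i$ gives a lift.

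Now collect the loci according to the value of $\sum(|I_i|-1)$. The sets $I_i$ can only grow in a limit, so each locus is closed in the union of the loci with the same value. The lifts therefore combine to a continuous lift on this union, and Lemma \ref{smooth} applies.
\end{proof}

The \emph{Schwarz genus} of a covering is the least number of open sets that cover the base and admit continuous sections. We quote the following result.

\begin{thm}[Vassiliev \cite{Vas88,Vas94}]\label{vassiliev}
The covering of the space of unordered configurations of $m$ distinct points in the plane by the space of ordered ones has Schwarz genus at least $m-D(m)+1$.
\end{thm}

\begin{prop}\label{sandwich}
We have $m-D(m)\leq\troot(n)\leq\tfac(n)\leq g(n)-1$.
\end{prop}

\begin{proof}
The first inequality follows by Smale's argument. Let $B$ be a compact deformation retract of the space of unordered configurations of $m$ points in the open upper half plane. The covering of Theorem \ref{vassiliev} keeps its genus when restricted to $B$. After scaling $B$, the formula
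\[ \{z_1,\dots,z_m\}\longmapsto x^{n-2m}\prod_i(x-z_i)(x-\bar z_i) \]
maps $B$ into $Q$. An algorithm with $\tau$ branchings has $\tau+1$ leaves. The output at a leaf is a rational map, which is defined and solves the root problem on an open neighbourhood of the inputs reaching that leaf. For small $\varepsilon$ it orders $z_1,\dots,z_m$ continuously there. Thus $\tau+1\geq m-D(m)+1$.

For the second inequality, order the two roots of a real quadratic by real part and then by imaginary part. They become continuous functions on $P_2$, so on compact sets they are uniform limits of polynomials. The multiset of roots depends continuously on a polynomial. Hence a sufficiently accurate factorization yields approximate roots without further branching.

Finally, let $U_1,\dots,U_g$ be an open cover of $Q$ with $\varepsilon$-sections $s_i$, and shrink it to a closed cover $C_i\subset U_i$. Choose polynomials $h_i$ that are positive on $C_i$ and negative on $Q\setminus U_i$. On the compact set $\{h_i\geq0\}\subset Q$, approximate $s_i$ by a polynomial $\varepsilon$-section. Test $h_1\geq0,\dots,h_{g-1}\geq0$ in turn, and use the section of the first successful test, or the last section if all tests fail. This takes $g-1$ branchings.
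\end{proof}

\begin{exm}[Degrees two and three]\label{cubic}
Clearly $g(2)=1$. Call a cubic \emph{balanced} if it has the form $(x-r)((x-r)^2-h^2)$ with $r$ and $h$ real. After a translation any cubic is $x^3-ax-b$, and it is balanced exactly when $b=0$ and $a\geq0$. An unbalanced cubic has a \emph{preferred root}. In these coordinates it is the unique positive root if $b>0$, the unique negative root if $b<0$, and $0$ if $b=0$. It is simple and varies continuously. Using this root on unbalanced cubics and $r$ on balanced ones, we get $g(3)\leq2$.

Along the loop $x^3-x\cos\theta-\sin\theta$, the preferred root extends to a path of simple roots that starts at $1$ for $\theta=0$ and ends at $-1$ for $\theta=2\pi$. A continuous solution of the root problem with small $\varepsilon$ would follow this path with one fixed coordinate. That is impossible on a loop, so $\troot(3)\geq1$.
\end{exm}

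\begin{exm}[Degree four]\label{quartic}
Let $u_1\leq\dots\leq u_4$ be the real parts of the roots of $f$, and let $v$ be their largest imaginary part. Where $u_2<u_3$, the two roots on the left give a real quadratic factor. Where $u_2=u_3$, all nonreal roots have real part $u_2$, and $(x-u_2)^2+v^2$ divides $f$. Each choice is continuous on its set, so $g(4)\leq2$.
\end{exm}

\section{The join diagram}\label{join}

This section replaces the map $\pi$ by a diagram of finite sets. Let $X\subset P_n$ be compact and semialgebraic. Call a triangulation of $X$ \emph{good} if, on each open simplex, the sequence of multiplicities of the real roots and the multiset of multiplicities of the nonreal roots are constant. Good triangulations exist, and their subdivisions are good.

Over an open simplex, $\pi$ is a trivial finite covering. Each sheet extends continuously to the closed simplex, because its set of limit values at a boundary point is a nonempty connected subset of a finite fibre. Let $Y_\sigma$ be the set of continuous sections of $\pi$ over the closed simplex $\sigma$. Evaluation at any interior point identifies $Y_\sigma$ with the fibre there.

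Let $\cC$ be the category of simplices, with one arrow $\sigma\to\tau$ whenever $\tau\subset\sigma$. Restriction makes $\sigma\mapsto Y_\sigma$ a functor on $\cC$. The nerve of $\cC$ is the barycentric subdivision of $X$. Let $\sigma^*$ be the dual block of $\sigma$, that is, the nerve of the simplices containing $\sigma$. For a diagram of spaces $(E_\sigma)$, a point of $\holim E_\sigma$ is a family of continuous maps
\[ s_\sigma:\sigma^*\longrightarrow E_\sigma \]
such that, for $\tau\subset\sigma$, the restriction of $s_\tau$ to $\sigma^*$ is $s_\sigma$ followed by $E_\sigma\to E_\tau$.

\begin{prop}\label{cover}
Suppose that $\holim J^gY_\sigma$ is nonempty for every subdivision of some good triangulation of $X$. Then, for every $\varepsilon>0$, the set $X$ is covered by $g$ open sets with $\varepsilon$-sections.
\end{prop}

\begin{proof}
Take $\delta$ from Lemma \ref{smooth}. Every section over a simplex of a subdivision is the restriction of one of the finitely many sections over the original simplices. We can therefore subdivide until all simplices, and all their images under sections, have diameter less than $\delta$.

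Choose a point $(s_\sigma)$ of the homotopy limit. The maps of the diagram preserve the join coordinates, so these define continuous functions $t_1,\dots,t_g$ on $X$ with sum $1$. For $f\in X$, let $\sigma(f)$ be the largest simplex whose dual block contains $f$. If $t_i(f)>0$, then the $i$th label of $s_{\sigma(f)}(f)$ is a section over $\sigma(f)$. Let $z_i(f)\in Y$ be its value at the barycentre. That barycentre and $f$ lie in a common simplex, so $|\pi z_i(f)-f|<\delta$.

If $f'$ is close to $f$, then $\sigma(f')\subset\sigma(f)$. By continuity of $s_{\sigma(f')}$, the $i$th label at $f'$ is the restriction of the $i$th label at $f$. Hence $|z_i(f')-z_i(f)|<\delta$. Now apply Lemma \ref{smooth} to each set $\{t_i>0\}$.
\end{proof}

\begin{obs}\label{obstruction}
We will use ordinary obstruction theory in the following form. Let $E_\sigma\to L_\sigma$ be a map of diagrams of simply connected spaces. The groups $\pi_j(L_\sigma,E_\sigma)$ do not depend on base points, and the obstructions to lifting a point of $\holim L_\sigma$ to $\holim E_\sigma$, up to homotopy, lie in
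\[ \dlim^j\pi_j(L_\sigma,E_\sigma). \]
This is because $\sigma\mapsto\sigma^*$ is a finite free cell diagram of contractible spaces, whose cellular chains form a projective resolution of the constant functor $\Z$. Taking $L_\sigma$ to be a point, we see that $\holim E_\sigma$ is nonempty if all the groups $\dlim^j\pi_{j-1}(E_\sigma)$ vanish.
\end{obs}

\section{Duality over the sphere}\label{duality}

From here until the Appendix we take $X=S$, with an arbitrary good triangulation. We prove a version of Atiyah duality for diagrams on $\cC$ whose maps need not be equivalences.

Let $[S]\in\pi_{n-1}(\Sigma^\infty_+S)$ be any class of degree one. For a diagram of spectra $F$ on $\cC$, the constant diagram with value $\holim F$ maps to $F$. Taking homotopy colimits gives $S_+\wedge\holim F\to\hocolim F$. Composing with $[S]$, we get a natural map
\[ \Phi_F:\Sigma^{n-1}\holim F\longrightarrow\hocolim F. \]
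For the constant diagram $\Sph$, it sends the unit $1\in\pi_0\holim\Sph$ to $[S]$.

\begin{prop}\label{dual}
The map $\Phi_F$ is an equivalence for every $F$.
\end{prop}

\begin{proof}
For a simplex $\sigma$ and a spectrum $A$, consider the free diagram whose value is $A$ on the faces of $\sigma$ and zero elsewhere. Every diagram is built from finitely many free diagrams by cofibre sequences, starting with the simplices of highest dimension. Both sides preserve cofibre sequences, so we may assume that $F$ is free.

Then $F$ maps to the constant diagram $A$, and the composite
\[ \hocolim F\longrightarrow S_+\wedge A\longrightarrow A \]
is an equivalence. Let $N\subset S$ be the nerve of the simplices not contained in $\sigma$. We have $\holim F=\operatorname{Map}(S/N,A)$. Under these identifications, $\Phi_F$ is evaluation on the image of $[S]$ in $\pi_{n-1}(\Sigma^\infty S/N)$. Now $N\simeq S\setminus\sigma$ is acyclic by Alexander duality. So the image of $[S]$ is an equivalence $\Sigma^{n-1}\Sph\to\Sigma^\infty S/N$, and the result follows.
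\end{proof}

Applying this to Eilenberg--Mac Lane spectra gives the following.

\begin{coro}\label{dualab}
For a diagram $(F_\sigma)$ of abelian groups, $\dlim^jF_\sigma$ is the homology in degree $n-1-j$ of the simplicial chain complex $C_i=\bigoplus_{\dim\sigma=i}F_\sigma$.
\end{coro}

\section{Configurations in the closed half plane}\label{strata}

A real polynomial is a configuration of points, with multiplicities, in the interior and on the boundary of the upper half plane. We now stratify the fibre powers of $\pi$ from this point of view. Interior points are grouped along vertical lines, as in Fox and Neuwirth \cite{FN62}. Collisions are handled by descents, as in the shelling of a Coxeter complex \cite{Bjo84}.

\subsection{The strata of the fibre powers}
For $s\geq1$, let $Y^{(s)}$ be the space of $s$-tuples of points of $Y$ with the same image in $P_n$.

\begin{prop}\label{BM}
We have $H^{BM}_i(Y^{(s)})=0$ for $i\leq n-m$.
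\end{prop}

\begin{proof}
Suppose that $f$ has $j$ roots in the open upper half plane, counted with multiplicity. List them by increasing real part, and by increasing imaginary part in case of a tie. Continue the list with the $n-2j$ real roots in increasing order. The \emph{type} of $f$ is the sequence $(j_1,\dots,j_r)$ of sizes of the groups of upper roots with a common real part. It is empty when $j=0$.

The polynomials of a given type have the following coordinates. There are $r$ strictly increasing real parts. In each group there is the lowest imaginary part, which is positive, and there are the gaps between consecutive imaginary parts. If $n>2j$, there are also the smallest real root and the gaps between consecutive real roots. Each gap ranges over $[0,\infty)$. The total number of coordinates is
\begin{equation}\label{dim}
r+j+(n-2j)=n-j+r\geq n-m+1,
\end{equation}
since $j\leq m$, and $r\geq1$ unless $j=0$.

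A point of $\pi^{-1}(f)$ is recorded by a word, which gives for each listed root the index of the factor containing it. The word is unique if we require it to be weakly increasing along each run of equal roots. Its first $j$ letters are distinct elements of $\{1,\dots,m\}$. Among the remaining letters, each of the other elements of $\{1,\dots,m\}$ occurs twice, and $m+1$ occurs once if $n$ is odd. Such a word records a factorization of $f$ exactly when, at each of its strict descents, the two corresponding roots are different.

Divide $Y^{(s)}$ into strata by fixing the type and the $s$ words. Fixing the words only requires certain gaps to be positive. So each stratum is homeomorphic to $\R^a\times[0,\infty)^b$, with $a+b$ given by \eqref{dim}. Its Borel--Moore homology is zero if $b>0$ and is concentrated in degree $a$ if $b=0$. In both cases it vanishes in degrees up to $n-m$.

Assign to a stratum the triple $(j,r,\ell)$, where $\ell$ is the total number of inversions of its words. Consider a limit of points of the stratum. If some upper root becomes real, then $j$ drops. If none does but two groups merge, then $r$ drops. Otherwise the type is unchanged, and the words of the limit are obtained by sorting along runs of equal roots. In that case either the words are unchanged or $\ell$ drops. Hence the lexicographic order on triples defines a finite filtration of $Y^{(s)}$ by closed sets, whose successive differences are topological disjoint unions of strata. The exact sequences of this filtration give the result.
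\end{proof}

\subsection{The vanishing theorem}
Since Proposition \ref{BM} holds for all $s$, it controls every coefficient system that is a functor of the fibre.

\begin{thm}\label{vanishing}
Let $F$ be any functor from nonempty finite sets to abelian groups that vanishes on a point. Then $\dlim^jF(Y_\sigma)=0$ for all $j\geq m$.
\end{thm}

\begin{proof}
For an arbitrary functor $F$, form the augmented chain complex with
\[ C_i(F)=\bigoplus_{\dim\sigma=i}F(Y_\sigma)\quad(i\geq0),\qquad C_{-1}(F)=F(\mathrm{point}), \]
and denote its homology by $h_i(F)$. We claim that $h_i(F)=0$ for $i<n-m$.

Suppose first that $F(A)=\Z[A^s]$. Then $C_*(F)$ is the augmented cellular chain complex of the part of $Y^{(s)}$ lying over $S$. By scaling, $Y^{(s)}$ is the open cone on this part. So $h_i(F)=H^{BM}_{i+1}(Y^{(s)})$, and the claim is Proposition \ref{BM}.

In general, Yoneda's lemma gives an exact sequence $0\to F'\to G\to F\to0$ in which $G$ is a direct sum of functors $\Z[A^s]$. It induces an exact sequence
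\[ h_i(G)\longrightarrow h_i(F)\longrightarrow h_{i-1}(F'). \]
The claim follows for all $F$ at once by induction on $i$, starting from $h_{-2}=0$.

If $F$ vanishes on a point, Corollary \ref{dualab} gives $\dlim^jF(Y_\sigma)=h_{n-1-j}(F)$, and this is zero for $j\geq m$.
\end{proof}

\begin{coro}\label{block}
We have $g(2m)\leq m$ for every $m\geq1$.
\end{coro}

\begin{proof}
For $m\leq2$ see Examples \ref{cubic} and \ref{quartic}. For $m\geq3$ the spaces $J^mA$ are simply connected, so $A\mapsto\pi_{j-1}(J^mA)$ is a functor vanishing on a point. It is zero for $j<m$. By Theorem \ref{vanishing} and Observation \ref{obstruction}, the space $\holim J^mY_\sigma$ is nonempty. Now use Proposition \ref{cover} and Observation \ref{sphere}.
\end{proof}

\section{Degrees and the topological complexity}\label{degrees}

To use fewer than $m$ sets we must deal with obstruction groups that Theorem \ref{vanishing} does not kill. The theorem does place them in the stable range. There the obstruction is a single class, which we will annihilate with maps of coprime degrees.

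\begin{prop}\label{criterion}
Let $g\geq3$ and $2g-2\geq m$. Suppose given maps $\varphi:S^{n-1}\to S$ whose degrees have greatest common divisor $1$. Suppose that, for each of them and each $\varepsilon>0$, the source is covered by $g$ open sets with $\varepsilon$-lifts of $\varphi$. Then $g(n)\leq g$.
\end{prop}

\begin{proof}
Put $E_\sigma=J^gY_\sigma$. Regarding $Y$ as a vector space, consider the fibrewise join
\[ E=\{(f,t,t_1y_1,\dots,t_gy_g)\mid f\in S,\ t\in\Delta^{g-1},\ y_i\in\pi^{-1}(f)\}. \]
It is obtained by gluing the spaces $\sigma\times E_\sigma$ along the restriction maps. Thus $E$ is a model for $\hocolim E_\sigma$, and the projection $E\to S$ is the map induced by collapsing each $E_\sigma$ to a point. Being compact and semialgebraic, $E$ is a retract of a neighbourhood in the ambient Euclidean space.

Take one of the maps $\varphi$, with $\varepsilon$-lifts $s_1,\dots,s_g$ and a subordinate partition of unity $t$. Consider the map $(\varphi,t,t_1s_1,\dots,t_gs_g)$ on $S^{n-1}$. As $\varepsilon\to0$ the images of these maps stay bounded, and all their limit points belong to $E$. So for small $\varepsilon$ we may compose with the retraction. We obtain a map $S^{n-1}\to E$ whose projection to $S$ is close to $\varphi$, and therefore has the same degree.

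A suitable integer combination of these maps is a class in $\pi_{n-1}(\Sigma^\infty_+E)$ whose image in $\pi_{n-1}(\Sigma^\infty_+S)$ has degree one. Use this image as the class $[S]$ of section \ref{duality}. By Proposition \ref{dual} and the naturality of $\Phi$, the unit $1$ lies in the image of
\[ \pi_0\holim\Sigma^\infty_+E_\sigma\longrightarrow\pi_0\holim\Sph. \]

For a nonempty finite set $A$, let $L(A)$ be the homotopy fibre over $1$ of the map $\Omega^\infty\Sigma^\infty_+J^gA\to\Omega^\infty\Sph$. We have just shown that $\holim L(Y_\sigma)$ is nonempty. There is a natural map $J^gA\to L(A)$. After a choice of base point it becomes the stabilization map $J^gA\to\Omega^\infty\Sigma^\infty J^gA$. Both spaces are simply connected, and the map is $(2g-3)$-connected by Freudenthal's theorem.

The groups $\pi_j(L(A),J^gA)$ are thus functors of $A$. They vanish when $A$ is a point, and they vanish identically for $j<2g-2$. Since $2g-2\geq m$, Theorem \ref{vanishing} shows that all the obstruction groups of Observation \ref{obstruction} are zero. Hence $\holim E_\sigma$ is nonempty. The good triangulation was arbitrary, so Proposition \ref{cover} and Observation \ref{sphere} give $g(n)\leq g$.
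\end{proof}

The required maps come from partial factorizations.

\begin{lem}\label{degree}
The multiplication map \eqref{mu} is proper and has degree $\pm m!/(q_1!\cdots q_k!)$.
\end{lem}

\begin{proof}
A bound on the product bounds its roots, and hence its factors, so $\mu$ is proper. Let $f$ have $m$ distinct roots in the open upper half plane. A point of $\mu^{-1}(f)$ is a distribution of these roots into ordered groups of sizes $q_1,\dots,q_k$. Up to a constant sign, the Jacobian of $\mu$ is the product of the pairwise resultants of the factors. In each pair, at least one factor has no real root. Their resultant is then the product of the values of the other factor at conjugate pairs of points, and it is positive. So all preimages of $f$ count with the same sign.
\end{proof}

Everything is now in place for the theorem announced in the Introduction.

\begin{thm}\label{main}
For $n\geq2$ and $n\neq3$ we have $\troot(n)=\tfac(n)=m-D(m)$. Moreover $\troot(3)=\tfac(3)=1$.
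\end{thm}

\begin{proof}
The case $n=3$ follows from Example \ref{cubic} and Proposition \ref{sandwich}. For the other degrees put $g=m-D(m)+1$. By Proposition \ref{sandwich} we only have to show that $g(n)\leq g$. For $n=2,4,5$ this is done in Examples \ref{cubic} and \ref{quartic} and in Proposition \ref{quintic}.

Let $m\geq3$. We have $D(m)=1$ for $m=3,4,5$, and $D(m)\leq\log_2(m+1)\leq m/2$ for $m\geq6$. Hence $g\geq3$ and $2g-2\geq m$.

For a prime $p$, use the base $p$ expansion to write $m=q_1+\dots+q_k$, where each $q_i$ is a power of $p$ and $k=D_p(m)$. The map $\mu$ of \eqref{mu} commutes with scaling. Restricting it to the unit sphere and scaling its values back to $S$, we obtain a map $\varphi_p:S^{n-1}\to S$ of the same degree. By Legendre's formula, the exponent of $p$ in $m!$ is
\[ \frac{m-k}{p-1}=\sum_i\frac{q_i-1}{p-1}, \]
which is also its exponent in $q_1!\cdots q_k!$. By Lemma \ref{degree}, the degree of $\varphi_p$ is prime to $p$. So the degrees of the maps $\varphi_p$ have no common prime factor.

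By Lemma \ref{product} and Corollary \ref{block}, the unit sphere of the source of $\mu$ is covered by
\[ 1+\sum_i(q_i-1)=m-D_p(m)+1\leq g \]
open sets with arbitrarily accurate lifts of $\mu$. Scaling turns them into arbitrarily accurate lifts of $\varphi_p$. Proposition \ref{criterion} now gives $g(n)\leq g$.
\end{proof}

\begin{coro}\label{complex}
The topological complexity of approximating all roots of a monic complex polynomial of degree $m$, with coefficients of modulus at most one, is $m-D(m)$.
\end{coro}

\begin{proof}
The lower bound is Vassiliev's. For the upper bound, note that the roots lie in the disc $|z|<2$. Translate them by $3i$, multiply the polynomial by its conjugate, and scale by a fixed constant to land in $Q\subset P_{2m}$. These steps are arithmetic. Factor the result with $\tfac(2m)$ branchings. If the precision is high enough, each quadratic factor has exactly one root in the upper half plane. Polynomial approximations to these roots, moved back to the original disc, solve the problem.
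\end{proof}

The theorem also applies to the eigenvalues of real $n\times n$ matrices with bounded entries, by means of characteristic polynomials and companion matrices. Our argument gives no useful bound on the number of arithmetic operations. It would be interesting to know whether the least number of branchings is compatible with a running time polynomial in $n$ and $\log(1/\varepsilon)$.

\appendix
\section{The equation of degree five}

For $g=2$ the joins are graphs, and Observation \ref{obstruction} does not apply. We use instead Goodwillie's form of the higher Blakers--Massey theorem \cite[Theorem 2.5]{Goo92}. The case we need is this. Let $I\mapsto E_I$ be a cube of spaces indexed by the subsets of a finite set. If the map $\hocolim_{I\subsetneq U}E_I\to E_U$ is $|U|$-connected for every nonempty $U$, then $E_\emptyset\to\holim_{I\neq\emptyset}E_I$ is $1$-connected.

\begin{prop}\label{quintic}
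We have $g(5)\leq2$.
\end{prop}

\begin{proof}
By translation and scaling, it suffices to cover the $3$-sphere $X\subset S$ of polynomials whose roots have sum zero. Let $T\subset X$ consist of the polynomials with real roots $x_1\leq\dots\leq x_5$. The four gaps between the roots identify $T$ with a tetrahedron. Let $Z\subset X$ consist of the polynomials with a nonreal or a multiple root. Then $X=T\cup Z$ and $T\cap Z=\partial T$.

Take any good triangulation in which $T$, $Z$ and the sets $C$, $C'$ below are subcomplexes. For a subcomplex $W$, let $\Gamma(W)$ be the homotopy limit of $J^2Y_\sigma$ over the simplices of $W$. Then $\Gamma(X)$ is the pullback of the restriction maps
\[ \Gamma(T)\longrightarrow\Gamma(\partial T)\longleftarrow\Gamma(Z), \]
and these are fibrations. The space $\Gamma(T)$ is nonempty, since the grouping $(x_1,x_2)$, $(x_3,x_4)$, $x_5$ is a section of $\pi$ over $T$. By Proposition \ref{cover}, it remains to show that $\Gamma(Z)$ is nonempty and that $\Gamma(\partial T)$ is path connected.

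\smallskip\noindent\emph{Step 1: $\Gamma(Z)$ is nonempty.}
Let $C$ and $C'$ be the subsets of $Z$ consisting, respectively, of the polynomials
\begin{align*}
&((x-u)^2+v^2)\,((x-u')^2+v^2)\,(x-r), && u\leq u',\ v\geq0,\\
&((x-u)^2+v^2)\,((x-r)^2-h^2)\,(x-r), && v,h\geq0.
\end{align*}
In each family the polynomial determines the parameters. So these formulas are continuous sections of $\pi$ over the compact sets $C$ and $C'$. The intersection $C\cap C'$ consists of the two points $f_\pm$ of the form $(x-u)^2(x-r)^3$.

There is also a continuous section over $Z\setminus(C\cup C')$. Off $C$, the factor $(x-u)^2+v^2$ with the largest $v\geq0$ is unique, and hence continuous. Off $C'$, the remaining cubic is unbalanced, and we split off its preferred root (Example \ref{cubic}).

Say that a simplex of $Z$ other than $f_\pm$ is of the first kind if it lies in $C\cup C'$, and of the second kind otherwise. Our three sections select an element $y_\sigma\in Y_\sigma$ for each such simplex. These elements are compatible with restriction between simplices of the same kind.

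Consider a point of a dual block $\tau^*$ in $Z$ that is a convex combination of barycentres of simplices other than $f_\pm$. Send it to
\[ t_1\,(y_{\sigma_1}|_\tau)+t_2\,(y_{\sigma_2}|_\tau)\in J^2Y_\tau, \]
where $t_i$ is the total weight of the simplices of the $i$th kind and $\sigma_i$ is any one of them. This defines compatible continuous maps $s_\tau$ for $\tau\neq f_\pm$. For $\tau=f_\pm$ it defines $s_\tau$ on the link of $f_\pm$ in $Z$, and we must extend over the cone on this link.

Near $f_\pm$ a polynomial splits uniquely into a quadratic and a cubic. The discriminant of the quadratic and the two coefficients of the centred cubic are local coordinates on $X$. In them, $T$ is the product of a half line with the region bounded by a cusp. So $Z$ is locally a topological half space, and the link is simply connected. Any map from the link to the graph $J^2Y_{f_\pm}$ is therefore null-homotopic, and the extension exists.

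\smallskip\noindent\emph{Step 2: $\Gamma(\partial T)$ is path connected.}
For $I\subset\{1,2,3,4\}$, let $Y_I$ be the set of rearrangements of the word $11223$, modulo the transpositions of positions $(i,i+1)$ with $i\in I$. We take $11223$ as base point. If $I$ is the set of gaps that vanish on the interior of $\sigma\subset\partial T$, then $Y_\sigma=Y_I$. The open star in $\partial T$ of each face of the tetrahedron is contractible. By cofinality, $\Gamma(\partial T)$ is thus the homotopy limit of $J^2Y_I$ over $1\leq|I|\leq3$. For $|I|=4$ the space $J^2Y_I$ is contractible, so
\[ \Gamma(\partial T)\simeq\holim_{I\neq\emptyset}J^2Y_I. \]
Since $J^2Y_\emptyset$ is connected, it is enough to check the hypothesis of Goodwillie's theorem for the cube $J^2Y_I\simeq\Sigma(Y_I\wedge Y_I)$.

Fix $U$ with $|U|=k\geq1$. Form the total complex of the cube $\Z[Y_I\times Y_I]$, $I\subset U$, with the term of $I$ in degree $k-|I|$. This term has a basis of pairs of words with no strict descent in $I$. Filter by the total number of inversions. In the associated graded complex, a pair of words contributes an acyclic summand unless every element of $U$ is a descent of one of the two words. In that case it contributes only for $I=\emptyset$. So the homology is concentrated in degree $k$. The same holds for the cube of reduced chains of $Y_I\wedge Y_I$, which is a direct summand.

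Put $H=\hocolim_{I\subsetneq U}Y_I\wedge Y_I$, a complex of dimension $k-1$. We have shown that each fibre of the map from $H$ to the discrete set $Y_U\wedge Y_U$ has reduced homology only in degree $k-1$. The suspension of each fibre is then a wedge of $k$-spheres up to homotopy. Consequently $\Sigma H$ is the wedge of $\Sigma(Y_U\wedge Y_U)$ with some $k$-spheres, and its retraction onto $\Sigma(Y_U\wedge Y_U)$ is $k$-connected. This is the required hypothesis.
\end{proof}

\end{document}
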